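# The grid theorem for perfect matching width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Norine conjectured in 2005 that every graph of large perfect matching width has a large grid as a matching minor. This was known for bipartite graphs, where it follows from the directed grid theorem. We show that the conjecture is false in general, and we prove the correct statement. Every graph of large perfect matching width contains a conformal bisubdivision of one of two graphs: a large wall, or that wall with one colour class replaced by triangles. Consequently, the conjecture holds for all graphs once tight cuts may be contracted.

## 1. Introduction

Graphs are finite. A subgraph $H$ of $G$ is *conformal* if $G-V(H)$ has a perfect matching. A *bisubdivision* replaces edges by paths of odd length. A *matching minor* is obtained from a conformal subgraph by repeatedly contracting both edges at a vertex of degree two.

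The *porosity* of an edge cut is the largest number of its edges in a perfect matching. In a cubic tree with leaf set $V(G)$, each edge defines a cut of $G$. The *perfect matching width* $\operatorname{pmw}(G)$ is the minimum, over such trees, of the largest porosity of these cuts.

Cuts of porosity one are the tight cuts. They generalise directed 1-separations, and Bowler, Gut, Hatzel, Kawarabayashi, Muzi and Reich [4] describe the resulting pieces canonically. For cuts of higher porosity, the basic question is the following.

**Conjecture (Norine [16]).** Every graph of sufficiently large perfect matching width has the $2k\times2k$ grid as a matching minor.

Hatzel, Rabinovich and Wiederrecht [11] proved the bipartite case (see also [9]) from the directed grid theorem of Kawarabayashi and Kreutzer [14], whose bounds have since been improved [5, 10]. The general case has remained open, and motivates recent work on bidirected graphs [1, 3]. One obstacle is that Menger's theorem fails for alternating paths, even approximately [2].

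For $k\ge2$, the *wall* $W_k$ has vertices $(i,j)$ with $1\le i\le k$ and $j\in\mathbb Z_{4k}$. It has all edges $(i,j)(i,j+1)$, and the edges $(i,j)(i+1,j)$ with $j\equiv2i$ or $2i+1\pmod 4$. It is a bisubdivision of a planar cubic bipartite graph, and the automorphism $j\mapsto1-j$ exchanges its colour classes. Obtain $W_k^\triangle$ by replacing each degree-three vertex of one colour class by a triangle.

**Theorem 1.** There is a function $f$ such that every graph $G$ with a perfect matching and $\operatorname{pmw}(G)\ge f(k)$ contains a conformal bisubdivision of $W_k$ or of $W_k^\triangle$.

**Theorem 2.** A graph containing a conformal bisubdivision of $W_k$ or $W_k^\triangle$ has perfect matching width $\Omega(k)$. However, no $W_k^\triangle$ has the $4\times4$ grid as a matching minor.

Thus the two walls characterise large perfect matching width, both are needed, and the conjecture is false. Contracting the triangles of $W_k^\triangle$, which are tight sets, gives $W_k$. Together with the bipartite case, this yields the following.

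**Corollary.** From every graph of sufficiently large perfect matching width, the $2k\times2k$ grid can be obtained by taking matching minors and contracting tight sets.

**Outline and sources.** Section 2 proves Theorem 2 and reduces Theorem 1 to a statement about *odd models*. Sections 3 and 4 develop tangle-like objects for barriers and a half-integral Menger theorem. Sections 5 and 6 split a highly connected graph into two highly connected pieces. Sections 7 and 8 build a chain of pieces and find a wall in it.

The minimum hitting set argument adapts an idea of Reed, Robertson, Seymour and Thomas [17]. The chain is modelled on the path-of-sets systems of Chekuri and Chuzhoy [6]. Representing alternating paths by a digraph goes back to Edmonds' blossom algorithm; see [1]. We use standard matching theory [15] and Ramsey theory freely, and do not estimate $f$.

## 2. Odd models and the two walls

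We quote two facts about bipartite graphs with perfect matchings.

**(Q1)** For every planar bipartite matching covered graph $J$, those with no $J$ matching minor have bounded perfect matching width [9, 11].

**(Q2)** Direct all edges from one colour class to the other and contract a perfect matching. The resulting *matching digraph* has directed treewidth bounded in terms of the perfect matching width [11]. Hence, for any vertex weights, we can delete boundedly many vertices so that each strong component has at most half the weight [12].

**Proof of Theorem 2.** Let $H$ be a conformal bisubdivision of either wall in $G$. It is a bisubdivision of a 3-edge-colourable cubic graph, so three perfect matchings of $G$ cover its edges. Each cut of an optimal tree therefore contains at most $3\operatorname{pmw}(G)$ edges of $H$. So $H$ has treewidth $O(\operatorname{pmw}(G))$, while it has a $k\times k$ grid minor.

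The second assertion also follows from the description of $\theta$-free graphs in [13]; here is a direct proof. Let $B$ be the untouched colour class. Then $W_k^\triangle-B$ has $|B|$ odd components. So every perfect matching has exactly one edge leaving each triangle, and deleting two vertices of $B$ leaves no perfect matching.

Suppose the grid is a matching minor. Undoing the contractions and discarding edges in no perfect matching gives a conformal bipartite matching covered subgraph $H$ with a vertex of degree three. If a vertex $y$ of a triangle $xyz$ had degree three in $H$, a perfect matching of $H$ using the third edge at $y$ would contain $xz$. Then $H$ would contain the triangle. So all degree-three vertices of $H$ lie in $B$.

Deleting two vertices of opposite colours from $H$ leaves a perfect matching, so these vertices all have the same colour in $H$. This is impossible, since all other degrees are two and the colour classes have equal size. ∎

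An *odd model* of $J$ in $G$ consists of:

- disjoint odd sets $V_u\subseteq V(G)$, for $u\in V(J)$, whose deletion leaves a graph with a perfect matching;
- for each edge $uv$ of $J$, an edge $xy$ with $x\in V_u$ and $y\in V_v$ such that $G[V_u]-x$ and $G[V_v]-y$ have perfect matchings.

We call $x$ and $y$ *ports*. Odd models compose, and every matching minor has an odd model. Sections 3–8 prove the following.

**Theorem 3.** For each $k$, the graphs with a perfect matching and no odd model of $W_k$ have bounded perfect matching width.

Let $F_n$ have vertices $a_{ij},b_{ij}$ for $1\le i,j\le n$, and edges $a_{ij}b_{ij}$, $b_{ij}a_{i,j+1}$ and $b_{ij}a_{i+1,j}$. For $4\mid n$, its *entrances* are the $a_{i1}$ with $i\le n/4$, and its *exits* are the $b_{in}$ with $i>3n/4$.

**Lemma 2.1.** If $1\le s\le n/6$, deleting any $s$ entrances and $s$ exits from $F_n$ leaves a graph with a perfect matching and with perfect matching width at least $s/2$.

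*Proof.* Consider disjoint lattice paths, moving right and down, from the deleted entrances to the deleted exits. They give a perfect matching: use the edges between consecutive points of the paths, and $a_{ij}b_{ij}$ at all other points.

Fix $3s$ points with $i+j=n+1$ and $n/4<i\le3n/4$. Any $s$ of them lie on such a system. The $r$th path from the top runs right to the $r$th chosen column from the right, down to the $r$th exit row, and right again.

Consider the undeleted $a_{ij}$ with $i+j\le n+1$ and $b_{ij}$ with $i+j\le n$. The matching edges among these vertices cover all of them except the unchosen $a_{ij}$ with $i+j=n+1$. Any cubic tree has a cut with at least $s$ of our $3s$ vertices $a_{ij}$ on each side. Choose the $s$ points on one side, then on the other. The difference between the numbers of covered $a$'s and $b$'s on the first side changes by $s$. So one of the two matchings has at least $s/2$ edges in the cut. ∎

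The next lemma is a rooted form of the classical $\theta$–$K_4$ theorem. Here $\theta$ consists of three parallel edges.

**Lemma 2.2.** Suppose a vertex $o$ of a multigraph has exactly three edges, each in a perfect matching. Then some conformal bisubdivision of $\theta$ or $K_4$ contains all three.

*Proof.* Choose perfect matchings $N_1,N_2,N_3$ through the three edges, with smallest union. The component of the union containing $o$ is a bisubdivision of a cubic multigraph $Q$, whose edges are coloured by the $N_i$. A fourth perfect matching of $Q$ could replace some $N_i$ and shrink the union, so there is none.

Hence $N_1\cup N_2$ is a Hamilton cycle of $Q$. If $Q\ne\theta$, every chord joins vertices at even distance, since otherwise it extends by cycle edges to a fourth matching. A shortest chord is then crossed by a chord on the other parity class. These two extend by cycle edges to a perfect matching, which must be $N_3$. So $Q=K_4$. ∎

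Apply this to a set $V_u$ with a new vertex joined to three ports. It shows that $V_u$ can be reduced conformally to a bisubdivided claw or triangle; fix one and call it the *type* of $u$. If only two ports are needed, $V_u$ reduces to a path of even length.

**Proof of Theorem 1 from Theorem 3.** Fix a large $s$. Let $J_n$ be $F_n$ with the extra edges $b_{n-s+r,n}a_{r1}$ for $1\le r\le s$. It is planar, bipartite and subcubic. It is matching covered, since its matching digraph is strongly connected. By Theorems 2 and 3 and (Q1), $G$ has an odd model of $J_N$, with $N$ as large as we wish.

Let $n=8s$. By Ramsey's theorem, there are $n$ rows and $n$ columns, with indices in $(s,N-s]$, at whose crossings all $a_{ij}$ have one type and all $b_{ij}$ have one type. Join the extra edges to the first $s$ and last $s$ chosen rows by nested lattice paths. This gives a conformal bisubdivision of $J_n$ in $J_N$ that branches only at these crossings.

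By Lemma 2.1 and (Q1), $J_n$ has an odd model of $W_k$. Being bipartite, it contains a conformal bisubdivision of $W_k$, by Lemma 2.2. So $G$ contains a conformal bisubdivision of $W_k$ with triangles at neither, one or both colour classes.

In the last case, take a perfect matching of the cubic graph underlying $W_k$. In each triangle, delete the side opposite the matched edge. Every unmatched edge is lengthened by two odd paths, so we obtain a conformal bisubdivision of $W_k$. ∎

## 3. Splits

Fix $k$, a graph $G$ with no odd model of $W_k$, and a perfect matching $M$. Constants may depend on $k$, but never on $G$. By (Q1), there is $p$ such that:

**(∗)** Every bipartite graph with a perfect matching and an odd model in $G$ has perfect matching width at most $p$.

From now on, a *subgraph* contains the $M$-edge at each of its vertices. All results about $G$ therefore apply to its subgraphs. For $Z\subseteq M$, we obtain $H-Z$ by deleting the ends of these edges. A *route* is an $M$-alternating path whose first and last edges are in $M$. A *measure* is a probability measure on $M$.

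A *split* of a subgraph $H$ is a pair $(Z,S)$, with $Z\subseteq M\cap E(H)$ and $S\subseteq V(H-Z)$, such that the $M$-mates of the vertices of $S$ lie in distinct components of $H-Z-S$. Its *guard* is $Z$, its *order* is $|Z|$, and its *parts* are the components of $H-Z-S$.

Exactly one $M$-edge leaves each odd part; this is its *base*. None leaves an even part. An $M$-edge *belongs* to a part if it has an end in it. The measure of a part is that of the edges belonging to it.

We can modify a split by:

1. restricting it to a smaller subgraph;
2. adding an $M$-edge to the guard;
3. combining it with a split of a union of its even parts;
4. enlarging $S$ so that all odd parts become factor-critical, using their Gallai–Edmonds decompositions. We call the result *critical*.

Each new part lies in an old part. Under the first two operations, new odd parts lie in old odd parts. Adding a base to the guard turns its part into a union of even parts.

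The Gallai–Edmonds theorem, applied after attaching a pendant vertex to $x$, also gives:

**(GE)** For each vertex $x$ of $H-Z$, there is a split $(Z,S)$ with $x\in S$ such that every vertex of every odd part ends a route from $x$ in $H-Z$.

The *digraph* of a split has the odd parts as vertices. There is an arc $C\to C'$ if $C$ is adjacent to the $S$-end of the base of $C'$. The *atoms* are the even parts and the strong components of this digraph.

For a critical split, this is the matching digraph of a bipartite graph with an odd model in $G$, so (Q2) applies. Moreover, each directed path lifts to a route from the base of its first part to the base of its last.

Call a route *directed* if it visits only odd parts, along a directed path, and enters each part after the first through its base.

**Lemma 3.1.** Let $(Z,S)$ be a split of $H$. In $H-Z$:

(a) A route is directed if it starts in $S$, or if it starts in an odd part and avoids its base.

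(b) Every route consists of a subroute inside one part, its *apex*, and two directed subroutes, its *arms*, which start in $S$ and lead to its ends. Any of the three may be empty.

(c) A route meets at most one even part. If both its end edges belong to a part $C$ and it avoids the base of $C$ (if any), it lies in $C$.

(d) A cycle containing the $M$-edge at each of its $S$-vertices lies in one part or follows a directed cycle, possibly a loop.

*Proof.* After entering a part through its base, a path can leave only along an edge outside $M$. This leads to $S$, and the path must then enter another part through its base. All four statements follow. ∎

**Lemma 3.2.** Given a measure and $\varepsilon>0$, any split can be refined to a critical split in which every strong component has measure at most $\varepsilon$. The order grows by an amount bounded in terms of $\varepsilon$.

*Proof.* Make the split critical. Apply (Q2) repeatedly to the strong components of measure above $\varepsilon$, deleting a vertex by adding its base to the guard. ∎

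A measure is *$q$-linked* in $H$ if every split of $H$ of order at most $q$ has a part of measure above $2/3$, called its *giant*. The measure is then $q$-linked in every larger subgraph. If a split of order $z$ has an even giant, the measure is $(q-z)$-linked in that giant.

**Proposition 3.3.** If no measure is $q$-linked in $G$, then $\operatorname{pmw}(G)$ is bounded in terms of $q$.

*Proof.* We use the following recursion twice. Let $E$ be a finite set with a family of sequences, called walks, that is closed under taking subwalks. A set is *$Z$-convex* if every walk avoiding $Z$ meets it in consecutive terms. It is *$b$-simple* if, for some $Z$ with $|Z|\le b$, every walk avoiding $Z$ enters or leaves it at most $b$ times.

Suppose that, for each nonempty $Y\subseteq E$, we can repeatedly bisect $E$ through $b$-simple sets so that every final piece either is a singleton, or is $Z'$-convex with $|Z'|\le a$ and contains at most $2/3$ of $Y$. Then $E$ can be bisected into singletons through $(b+3a+3)$-simple sets.

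Indeed, let $X$ be $Z$-convex with $|Z|\le3a+2$. Split off some $x\in X$, put $Y=Z+x$, and intersect the bisections for $Y$ with $X-x$. For a non-singleton piece $A$, the set $A\cap(X-x)$ is convex for $Z'\cup(Y\cap A)$, which has size at most $3a+2$. So we can recurse.

First apply this to directed walks in the digraph of a critical split. The hypothesis follows from (Q2): peel off the deleted vertices, and then the strong components in topological order.

Now take $E=M$. The walks are the sequences of $M$-edges along routes, or along walks winding around an alternating cycle. Given $Y$, take a critical split of order at most $q$ in which no part has more than $2/3$ of $Y$. Peel off the guard edges and then the even parts. Bisect the odd parts as in the digraph, and finally separate each base from its part. By Lemma 3.1, the hypothesis holds with $a=q+1$ and bounded $b$.

It remains to bound the porosity of a $b$-simple set, with witness $Z$. For a perfect matching $N$, the cycles of $M\triangle N$ avoiding $Z$ do not cross the cut. Deleting $Z$ from the others leaves at most $b$ routes. So the porosity is at most $b^2+2b$. ∎

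**Lemma 3.4.** Let $\mathcal N$ be a set of measures. Let $T\subseteq M$ be a smallest set such that no member of $\mathcal N$ is $j$-linked in $G-T$. Let $T'\subseteq T$, and let $(Z,S)$ be a split of $G'=G-(T\setminus T')$. Suppose a part $C$ has measure above $2/3$ for every member of $\mathcal N$ that is $j$-linked in $G'-Z$. Then all but at most $|Z|+1$ edges of $T'$ belong to $C$.

*Proof.* Let $T^*$ consist of $T\setminus T'$, $Z$, the base of $C$, and the edges of $T'$ belonging to $C$. Suppose $\nu\in\mathcal N$ is $j$-linked in $G-T^*$. The restricted split has order zero and an even giant inside $C$. So $\nu$ is $j$-linked in this giant, which lies in $G-T$, a contradiction. Hence $|T^*|\ge|T|$. ∎

Take $\mathcal N=\{\nu\}$ and $j=0$. We see that a measure $q$-linked in $H$ has a *$q$-core*: a set $U$ of more than $q$ edges of $M\cap E(H)$ such that, in every split of order $z\le q$, all but at most $z+1$ edges of $U$ belong to the giant. It remains a core in larger subgraphs.

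## 4. Connectivity

For disjoint vertex sets $A,B$ of a graph $H$, put
$$\lambda(A,B)=\min_D\bigl(|D|-o(D)\bigr).$$
Here $D$ ranges over the vertex sets meeting all $A$–$B$ paths, and $o(D)$ counts the odd components of $H-D$ disjoint from $A\cup B$.

When $|A|=|B|$, a *conformal $A$–$B$ linkage* consists of $|A|$ disjoint $A$–$B$ paths whose deletion leaves a graph with a perfect matching. We quote the path-matching theorem of Cunningham and Geelen [7], in the form of Frank and Szegő [8].

**(Q3)** Let $\Theta$ be the Tutte matrix of any graph $H$, with vertex set $V$. Then
$$\operatorname{rank}\Theta[V\setminus B,V\setminus A]=|V\setminus(A\cup B)|+\lambda(A,B).$$
If $|A|=|B|$, a conformal $A$–$B$ linkage exists exactly when $\lambda(A,B)=|A|$.

Call a family of routes *half-integral* if no vertex lies on three members.

**Lemma 4.1.** Let $H$ be a subgraph of $G$, and let $\lambda=\lambda(A,B)$.

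(a) Some split of order at most $\lambda$ has no part meeting both $A$ and $B$, and no odd part meeting $A\cup B$.

(b) The function $\lambda(\cdot,B)$ is a matroid rank function.

(c) There is a half-integral family of $\lambda$ routes from $A$ to $B$ with distinct ends.

*Proof.* (a) Take an optimal $D$. For each counted component, choose an $M$-edge to $D$. Let $S$ consist of the ends of these edges in $D$, and $Z$ of the $M$-edges at $D\setminus S$.

(b) The matrix $\Theta$ is invertible. Complementary submatrices of a matrix and its inverse have equal nullity, so (Q3) gives $\lambda(A,B)=\operatorname{rank}\Theta^{-1}[A,B]$.

(c) Write $\operatorname{Pf}(\cdot)$ for the Pfaffian of the Tutte matrix, so that $(\Theta^{-1})_{ab}=\pm\operatorname{Pf}(H-a-b)/\operatorname{Pf}(H)$. The symmetric difference of $M$ with a perfect matching of $H-a-b$ contains an $a$–$b$ route. This settles $\lambda\le1$.

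Otherwise, take a nonsingular submatrix $\Theta^{-1}[A',B']$ of size $\lambda$. Jacobi's identity gives
$$\sum_{\pi}\pm\prod_{a\in A'}\operatorname{Pf}(H-a-\pi(a))=\pm\det\Theta[V\setminus B',V\setminus A']\cdot\operatorname{Pf}(H)^{\lambda-2},$$
where $\pi$ ranges over the bijections $A'\to B'$.

On the right, choose a monomial of least degree in the variables outside $M$. Since $\operatorname{Pf}(H)$ has a unique term without such variables, they all come from the determinant. With multiplicity, these edges cover each vertex at most twice, and each vertex of $A'\cup B'$ at most once. The monomial occurs in one product on the left, and the corresponding matchings give the required routes. ∎

Let $U$ be a $q$-core of a measure in $H$, and let $s\le q$. A vertex set $X$ is *$s$-attached* to this measure if, for every split $(Z,S)$ of order at most $s$, some route in $H-Z$ starts in $X$ and contains an edge belonging to the giant.

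**Lemma 4.2.** (a) If a half-integral family of $4s+3$ routes starts in $X$ and has all last edges in $U$, then $X$ is $s$-attached.

(b) Suppose $X$ is $s$-attached, and $B$ is disjoint from $X$ and contains both ends of $s+2$ edges of $U$. Then $\lambda(X,B)>s$.

*Proof.* (a) At most $2s$ routes meet the guard, and at most $2s+2$ have a last edge not belonging to the giant.

(b) Otherwise take the split of Lemma 4.1(a). Its giant meets $B$, so it is even and avoids $X$. A route avoiding the guard and meeting the giant has its ends in the giant or in odd parts, hence not in $X$. ∎

A vertex set $X$ is *flexible* in $H$ if $H-R$ has a conformal $A$–$B$ linkage for all disjoint $R,A,B\subseteq X$ with $|A|=|B|$, provided that $A\ne\emptyset$ or $|R|$ is even. For $A=\emptyset$, this means that $H-R$ has a perfect matching.

**Lemma 4.3.** Suppose $X$ is $t$-attached, $Y$ is $(t+t')$-attached, and $q$ is large in terms of $t$, $t'$ and $m=|X\cup Y|$. Then there are disjoint $X_0\subseteq X$ and $Y_0\subseteq Y$, of sizes $t$ and $t'$, whose union is flexible.

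*Proof.* Call $L\subseteq X\cup Y$ *bad* if there are a vertex set $D$ and a component $C$ of $H-D$ such that:

- $C$ avoids $L$ and contains all but at most $m+2$ edges of $U$;
- $|D|$ minus the number of other odd components avoiding $L$ is less than $|L|$.

Choose one $C$ for each bad set. Let $B^*$ be their intersection, with $X\cup Y$ removed. Then $\lambda(L,B^*)<|L|$ for every bad $L$. By Lemmas 4.2(b) and 4.1(b), we can choose $X_0,Y_0$ with union independent for $\lambda(\cdot,B^*)$. This union has no bad subset.

Suppose $R,A,B$ violate flexibility. By (Q3), some $D\supseteq R$ separates $A$ from $B$ and satisfies $|D|-o(D)\le|R|+|A|-1$. If $A=\emptyset$, parity improves the bound to $|R|-2$. As in Lemma 4.1(a), $D$ gives a split of order at most $m$. Its giant lies in a component $C$ of $H-D$.

If $C$ meets $A$, then $R\cup B$ is bad. If $C$ meets $B$, then $R\cup A$ is bad. Otherwise $R\cup A\cup B$ is bad. ∎

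**Lemma 4.4.** Let $X,Y$ be disjoint vertex sets of a subgraph $H$, and let $s\ge1$. One of the following holds.

- $H-X'-Y'$ has a perfect matching for some $X'\subseteq X$ and $Y'\subseteq Y$ with $2s\le|X'|=|Y'|\le4s$.
- Some split $(Z,S)$ of order at most $4s$ has $X$ or $Y$ contained in $S\cup V(Z)$.

*Proof.* Attach a pendant vertex to each vertex of $X\cup Y$. The sets of pendant vertices that a matching can cover together with $V(H)$ form a matroid. By the Tutte–Berge formula, those at $X$ have rank at least
$$\min_{D\supseteq X}\bigl(|D|-\operatorname{odd}(H-D)\bigr).$$
If this minimum is below $4s$, for $X$ or for $Y$, construct the split as in Lemma 4.1(a).

Otherwise, one matching covers $V(H)$ and $2s$ pendant vertices on each side. Comparing it with $M$ gives at most $4s$ disjoint routes with ends in $X\cup Y$, with at least $2s$ ends on each side. Discard $X$–$X$ or $Y$–$Y$ routes until the two numbers agree, and switch $M$ along the rest. ∎

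## 5. Fences

An *$n$-fence* consists of disjoint subgraphs, called *cells*, indexed by $1\le i,j\le n$. Each cell is the union of a *right route* and a *down route* starting at the same vertex $a_{ij}$, its *entry*. Their last vertices are adjacent to $a_{i,j+1}$ and $a_{i+1,j}$ respectively, where these exist.

Lattice paths give *fence routes*, which can be traversed forwards (direction $+$) or backwards (direction $-$). The *rows* are the horizontal ones. The entries, and the cells with their entries removed, form an odd model of $F_n$.

**Lemma 5.1.** There is $q_0$ such that, for every $c$ and all sufficiently large $n$, the following holds. For every $n$-fence in $G$, some split of $G$ of order at most $q_0$ has no part containing $n-c$ of the rows.

*Proof.* Put $s=p+1$. Let $q_1$ bound the order obtained by applying Lemma 3.2, with $\varepsilon=1/4$, to a split of order at most $4s$. Put $q_0=3q_1$, and suppose a fence violates the statement.

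Let $h$ be a large multiple of four, and let $m=3(2q_1+1)$. Along the diagonal, choose $h\times h$ blocks of cells
$$B^{--},\ B^-,\ B_1,\dots,B_m,\ B^+,\ B^{++}.$$
Leave a row and column between consecutive blocks, and more than $c$ rows at each end.

Give each diagonal cell of $B^\pm$ a *test edge*. In $B^+$ it is the last edge of the down route, and in $B^-$ it is the $M$-edge at the entry. We use the uniform measure on these $2h$ edges.

*A split for each block.* Apply Lemma 4.4 to $G-B_i$. Let $Y$ consist of the vertices just before $B_i$ on its first $h/4$ rows, and $X$ of those just after it on its last $h/4$ rows. The first outcome would give an odd model of $F_h$ with between $2s$ and $4s$ entrances, and as many exits, deleted. This contradicts Lemma 2.1 and (∗).

So $G-B_i$ has a critical split $(Z_i,S_i)$ of order at most $q_1$, with $X$ or $Y$ inside $S_i\cup V(Z_i)$, in which every strong component has at most $h/2$ test edges.

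By Turán's theorem, choose three blocks $B_i$ such that no guard meets a cell in the rows of the other two blocks, or in the row just below either. Let $Z$ be the union of their guards. In each of $B^{++}$ and $B^{--}$, choose a diagonal cell whose row and column have no cell meeting $Z$. Let $z^+$ be the entry of the first. In the second, let $z^-$ be the first vertex of the reversed right route that lies on the down route.

*Returning routes.* For $\sigma\in\{+,-\}$, apply (GE) to $z^\sigma$ in $G-Z$. The fence route from $z^\sigma$ along its column in direction $\sigma$ meets more than $c$ rows. So the part containing $n-c$ rows is odd.

Hence there is a route $J^\sigma$ in $G-Z$ from $z^\sigma$ that meets the three blocks exactly in its last edge. One of the three, say $B_i$, meets neither $J^+$ nor $J^-$. From now on we use the split $(Z_i,S_i)$, and only routes in $G-B_i-Z_i$.

*Starts.* A *start* consists of an $M$-edge $e$, a cell route containing it, and a direction $\sigma$. Its *continuations* are the fence routes that begin with $e$ and follow that cell route in direction $\sigma$. It is *good* if all its continuations are directed, and one of them runs along a row between $B^-$ and $B^+$, past the columns of $B^\sigma$.

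We claim that a good start forces $z^\sigma\in S_i$. Take any of the at least $h-2q_1>h/2$ diagonal cells $u$ of $B^\sigma$ whose row and column have no cell meeting $Z_i$. Continue along the row, and then along the column of $u$, to $u$. From there, reach the cell of $z^\sigma$ in two ways: vertically first, or horizontally first. The first route contains the test edge of $u$. After that edge, it does not meet the second route before $z^\sigma$.

Suppose $z^\sigma$ lies in an odd part $C$. Both routes are directed, so they start in $C$ or both enter it through its base. The first route therefore enters $C$ no later than the test edge, and this edge belongs to $C$. That holds for more than $h/2$ test edges, a contradiction.

This proves the claim. It also gives, for more than $h/2$ test edges of $B^\sigma$, a directed route from $e$ through that test edge to the base at $z^\sigma$.

*Closing a walk.* Some vertex of $X$ or $Y$ lies in $S_i$ and on a row avoiding $Z_i$. This gives a good start.

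Whenever $z^\sigma\in S_i$, the route $J^\sigma$ is directed, so its last edge $e$ belongs to an odd part. Choose a cell route through $e$. If $e$ is a base, one direction starts in $S_i$. Otherwise, the forward and backward continuations share only $e$, so in one direction they all avoid the base of that part. By Lemma 3.1(a) and the choice of the three blocks, $e$ gives another good start.

Iterating, some sign repeats. So more than $h/2$ test edges lie in one strong component, a contradiction. ∎

## 6. Two disjoint linked subgraphs

Given a $w$-linked measure $\mu$ in $G$, call a measure $\nu$ *central* if the $\mu$-giant of every split of $G$ of order at most $w$ has $\nu$-measure above $2/3$.

**Proposition 6.1.** For every $w\ge q_0$ there is $q$ with the following property. If $\mu$ is $q$-linked in $G$, then $G$ has two disjoint subgraphs, in each of which some central measure is $w$-linked.

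*Proof.* Suppose not. Let $T\subseteq M$ be a smallest set such that no central measure is $(w+1)$-linked in $G-T$. Then $|T|\ge q-w$. Moreover:

**(T)** For every $T'\subseteq T$ and every split of $G-(T\setminus T')$ of order $z$, all but at most $z+1$ edges of $T'$ belong to one part. For a split of $G$ of order at most $w$, that part is the $\mu$-giant.

To see this, consider the central measures that are still $(w+1)$-linked after deleting the guard. If there are none, then $|T'|\le z$. Otherwise each has a part of measure above $2/3$, and is $w$-linked in that part with its base removed. By assumption, this part is the same for all of them. Now Lemma 3.4 gives both assertions.

A *$T$-route* has both end edges in $T$. Put $c=4w+4$. A family of routes is *good* if:

- it is half-integral;
- each member has at most 400 edges of $T$;
- in every split of $G$ of order at most $w$, all but at most $c$ members lie in the $\mu$-giant.

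By (T) and Lemma 3.1(c), disjoint $T$-routes satisfy the last condition with at most $2w+2$ exceptions.

### Step 1. Good families cannot cross completely

*There is $s$ such that any two good families of size $s$ contain a disjoint pair of routes, one from each.*

Suppose not, with $s$ huge. For each pair, choose a common $M$-edge, its *mark*. Deleting $T$ cuts each member into at most 401 routes, and each member has at most 800 partners with marks in $T$. By Ramsey's theorem, we may pass to large subfamilies, and then to subroutes, so that all members lie in $G-T$.

Let $\nu$ be the distribution of the mark of a random pair, and fix a small $\varepsilon$. Once the families have size above $3c/\varepsilon$, conditioning $\nu$ on any set of measure above $\varepsilon$ gives a central measure. That measure is not $(w+1)$-linked in any subgraph of $G-T$.

Start with the empty split of $G-T$. For each part of measure above $\varepsilon$, add its base to the guard, and split the remainder if it is still that heavy. Each round shrinks the heavy parts by a factor of $2/3$. After applying Lemma 3.2, we have a critical split whose atoms have measure at most $\varepsilon$. Its order is bounded in terms of $w$ and $\varepsilon$.

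Choose random subfamilies of a large fixed size, taking $\varepsilon$ small and then $s$ large. With positive probability they avoid the guard, and pairs differing in both members have marks in different atoms.

By Ramsey's theorem, we may assume that the marks of each family lie always in the apex, always on the first arm, or always on the second. They cannot lie in the apexes of both families, since all marks would then lie in one part. Nor can they lie in the apexes of just one, since all members of the other would then share a base.

So the arms give directed paths $P_i,Q_j$ in the digraph, with no vertex on three paths of one family. The marks give vertices $z_{ij}\in P_i\cap Q_j$.

Order the strong components topologically. By the product Ramsey theorem, we may assume that, for $i<i'$ and $j<j'$, the comparisons of $z_{ij}$ with $z_{i'j'}$ and of $z_{ij'}$ with $z_{i'j}$ are constant. We may also assume that the marks are monotone along the paths, in the same sense throughout each family.

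Exchange the families and reverse their numberings if necessary. Then $z_{ij}$ lies in an earlier component than $z_{i'j'}$ whenever $i<i'$ and $j\ne j'$. After discarding every other $P_i$, this holds for $j=j'$ too. Number the $Q_j$ so that each $P_i$ meets its marks in increasing order of $j$.

Keep $2t$ of the $Q_j$, with $t$ large, and far more of the $P_i$. Cut the topological order into *slabs*, each containing the marks of one $P_i$. By Menger's theorem, the union of the $Q_j$ contains $t$ disjoint directed paths, called *lines*, from their first marks to their last marks. Label each passage of a line between slabs by some $j$ such that $Q_j$ contains the arc used.

Suppose a line $L$ enters slab $i$ with label $j$, and $L'$ leaves it with label $j'\ge j$. Then $L$ reaches $L'$ within the slab, via $Q_j$, $P_i$ and $Q_{j'}$. So if neither of two lines reaches the other in a slab, the sum of their labels drops. Thus, in every *zone* of $4t$ consecutive inner slabs, one of any two lines reaches the other.

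For each zone, form a digraph on the lines. It has an arc $L\to L'$ if the zone contains a directed path from $L$ to $L'$ internally disjoint from all lines. Many zones give the same digraph $A$.

Given $n$, if $t$ is large, there are distinct lines $L_0,\dots,L_n$ such that $A$ has a path from each $L_{i-1}$ to $L_i$ internally avoiding all of them. This is clear if $A$ has a directed path of length $n$. Otherwise $A$ has at most $n$ strong components, so one is large. Fix a vertex in it and, for every other vertex, paths to and from the fixed one. By Turán's theorem, we can choose $n+1$ vertices none of which lies on the paths of another.

Realise these paths of $A$ using a later zone for each successive arc, moving along lines between zones. Do this for $i=1,\dots,n$ in order, and repeat $n$ times. The resulting directed paths are disjoint, and arrivals and departures alternate along each of $L_1,\dots,L_{n-1}$.

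Lift everything to $G$. We obtain an $n$-fence whose entries are the $S$-ends of the bases at the arrivals, and whose rows lie on the lifted lines $L_1,\dots,L_n$.

Distinct lifted lines start on distinct members of a good family, and likewise end on distinct members. By Lemma 3.1(c), in every split of $G$ of order at most $w$, all but at most $2c+w+1$ of them lie in the $\mu$-giant. For large $n$, this contradicts Lemma 5.1.

### Step 2. Routing between all pairs

*Fix $d,h,m$ and $c'\le20$, and let $N$ be large. Suppose each $d$-subset $\alpha$ of an $N$-set indexes $h$ $T$-routes, called carriers, and $h$ vertices on them, called roots. Suppose each carrier has at most $c'$ edges of $T$, and carriers of disjoint sets are disjoint.*

*Then, within some $m$-subset, any two roots of disjoint sets $\alpha,\beta$ can be joined by a route with at most $20c'$ edges of $T$, indexed by $\alpha\cup\beta$. Moreover, any two of these routes or carriers with disjoint index sets are disjoint.*

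Let $\ell$ be large and put $\ell'=4\ell+2$. Take $2\ell'$ disjoint $d$-sets and one root of each, and divide these roots into sets $A,B$ of size $\ell'$. Let $T'$ consist of the $T$-edges on the corresponding carriers, and work in $G-(T\setminus T')$.

In the split of Lemma 4.1(a), one part contains all but at most $2\lambda(A,B)+2$ of these carriers, by (T). It misses $A$ or $B$, so $\lambda(A,B)\ge2\ell$. Lemma 4.1(c) gives $2\ell$ routes using at most $2|T'|\le20c'\ell$ edges of $T$ in total. So $\ell$ of them use at most $20c'$ each. Their ends lie on distinct disjoint carriers, so they form a good family by Lemma 3.1(c).

Number the roots and carriers of each $d$-set. For each two root numbers, choose such families greedily, never serving a pair $(\alpha,\beta)$ twice. The unserved pairs contain no complete $\ell'\times\ell'$ pattern on disjoint sets. By convexity, their density is $o(1)$ as $N\to\infty$. Similarly, almost all carriers with a given number can be grouped into good families of size $\ell$.

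By Step 1 and the Kővári–Sós–Turán theorem, between any two of these families at most a fraction $\delta$ of the pairs intersect, where $\delta\to0$ as $\ell\to\infty$.

Choose $m$ indices at random. A required route is missing with probability $o(1)$. Two routes or carriers with disjoint index sets intersect with probability at most $\delta+o(1)$. The number of these events depends only on $d,h,m$, so a union bound completes the step.

### Step 3. Building linked subgraphs

Apply Step 2 with $d=1$ and the edges of $T$ as carriers. On a large set of indices we obtain $T$-routes $P_{ij}$, with end edges $i$ and $j$ and at most 20 edges of $T$. Routes for disjoint pairs are disjoint.

Let $\Omega$ be a large toroidal grid. Assign distinct indices to its vertices $v$ and its incidences $(v,e)$. Call $P_{v,(v,e)}$ a *spoke*. For $e=vv'$, let the *bar* of $e$ be a minimal subroute of $P_{(v,e),(v',e)}$ meeting both corresponding spokes. Choose it by a rule depending only on the four indices involved.

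At each $v$, take the four bars in turn. From the end of each, follow its spoke towards the $T$-edge $v$, stopping there or at the first $M$-edge already used. Call the end edges of these subroutes the *corners* of $v$.

Let $\Gamma$ be the union of all bars and these subroutes. Each cycle of $\Omega$ gives a cycle in $\Gamma$ that runs along the corresponding bars and alternates except at corners.

The corners of $v$ depend only on a set $\alpha_v$ of 13 indices and on their roles. These are $v$, its four neighbours and the eight incidences between them. Apply Step 2 again with $d=13$. The carriers of $\alpha$ are all $P_{ij}$ with $i,j\in\alpha$, and its roots are both ends of all its possible corners.

Build $\Gamma$ on the resulting indices. Obtain $H$ by adding the routes between roots of disjoint sets $\alpha_v,\alpha_{v'}$. Let $\nu$ be uniform on one $M$-edge from each bar. It is central, since the bars lie on disjoint $T$-routes.

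We claim that $\nu$ is $(w+1)$-linked in $H$. Otherwise Lemma 3.2 gives a split of $H$, of order bounded in terms of $w$, with no atom of measure above $2/3$.

The routes and carriers through one guard edge have pairwise intersecting index sets, and each index lies in at most five sets $\alpha_v$. So, after discarding boundedly many vertices of $\Omega$, the routes and carriers of the remaining vertices avoid the guard.

No route avoiding the guard has both ends in $S$. Hence any two remaining vertices that each have a corner which is a base have intersecting sets $\alpha_v$. There are boundedly many such vertices; discard them too.

By Lemma 3.1(d), the bars of each remaining cycle of $\Omega$ lie in one atom. The untouched rows and columns form a 2-connected graph with more than $2/3$ of the edges, and any two of its edges lie on a common cycle. So one atom has measure above $2/3$, a contradiction.

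Doing this on two disjoint sets of indices gives two disjoint subgraphs as required. ∎

## 7. A chain of flexible subgraphs

A vertex set is *tied* to a core $U$ if there is a half-integral family of routes, one from each of its vertices, with last edges in $U$.

**Lemma 7.1.** For all $t,s'$ there is $s$ such that for every $q'$ there is $q$ with the following property. Suppose an $s$-set $X$ is tied to a $q$-core in $G$. Then there are disjoint subgraphs $K,G'$, and $s'$ disjoint edges matching a set $Y\subseteq V(K)$ to a set $X'\subseteq V(G')$, such that:

- $X'$ is tied to a $q'$-core in $G'$;
- for some $t$-set $X_0\subseteq(X\cap V(K))\setminus Y$, the set $X_0\cup Y$ is flexible in $K$.

*Proof.* Put
$$b=8(t+s')+6,\qquad n=50(b+1),\qquad a=n+t+2,\qquad s_1=8a+6,\qquad s=4s_1+3.$$
Choose $w$ much larger than these numbers and $q'$. All cores below can then be taken as large as needed.

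Proposition 6.1 gives disjoint $H_1,H_2$, with $w$-linked central measures $\nu_1,\nu_2$ and cores $U_1,U_2$. In splits of $G$ of order at most $w$, these measures have the same giant as the original one. So Lemmas 4.2 and 4.1(c) give a half-integral family of $s_1$ routes from $X$ to $U_1$.

*Attaching $X$ to one side.* For a route $P$, let $\rho_i(P)$ be the least order of a split of $H_i$ whose $\nu_i$-giant is even and avoids $P$. Extending $P$ by one $M$-edge raises $\rho_i$ by at most one.

Stop each of our routes as soon as some $\rho_i$ exceeds $a$, and assign it to that $i$. Assign routes that are never stopped to $i=1$. At least $4a+3$ routes are assigned to the same $i$; let $j$ be the other index.

Take the splits of $H_j$ witnessing $\rho_j$ for these routes, and restrict each in turn to the previous even giant. This gives an even giant $C^*$ that avoids all these routes, for a split of $H_j$ of order at most $s_1(a+1)$.

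We claim that $X$ is $a$-attached to $\nu_i$ in $G-C^*$. Take a split of order at most $a$, with guard $Z$. By counting, either an unstopped route avoids $Z$ and has its last edge belonging to the giant, or a stopped route $P$ avoids $Z$.

In the second case, apply (GE) to the first vertex of $P$. The giant of that split is odd, since otherwise its restriction to $H_i$ would show $\rho_i(P)\le a$. So every edge belonging to it lies on a route from $X$ avoiding $Z$. The two giants share an edge, which proves the claim.

*Connecting the sides.* Write $\nu=\nu_i$ and $\nu'=\nu_j$. Start with the disjoint union of $G-C^*$ and $C^*$, and add the other edges of $G$ one at a time. Consider the least order of a split in which $\nu$ and $\nu'$ have different giants. It starts at zero, ends above $w$, and rises by at most one at each step. Let $G_1$ be a graph in which it equals $n$.

Take such a split of $G_1$, and add the bases of its two giants to the guard. We get a guard $Z$ with $|Z|\le n+2$ and even giants $C,C'$. Choose cores $U$ of $\nu$ in $C$ and $U'$ of $\nu'$ in $C'$.

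Lemma 4.1(a) shows that $\lambda(V(U),V(U'))\ge n$ in $G_1$. Take a half-integral family of $n$ routes from $U$ to $U'$ in $G_1$. At least $n/2$ of them have at most four edges of $Z$; call this family $\mathcal P_0$.

Put $C_0=C'$. Given $C_r$ and $\mathcal P_r$, let $X_r$ consist of the first vertices in $C_r$ of the members of $\mathcal P_r$. Stop if $X_r$ is $b$-attached to $\nu'$ in $C_r$.

Otherwise, take a split of $C_r$ witnessing the failure, and add the base of its giant to the guard. Let $C_{r+1}$ be the resulting even giant. Let $\mathcal P_{r+1}$ consist of the members of $\mathcal P_r$ that avoid the new guard and end in $C_{r+1}$.

Each member of $\mathcal P_{r+1}$ has an edge of $Z$ between its first entries into $C_r$ and $C_{r+1}$. Otherwise Lemma 3.1(c) would keep that subroute in $C_r$, contradicting the choice of split.

Five rounds discard at most $20(b+1)+2<n/2$ routes, by half-integrality and the core property. A survivor would have five edges of $Z$. So we stop at some $r\le4$.

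Put $G'=C_r$ and $K=G-V(C_r)$. By Lemmas 4.2(b) and 4.1(c), some $b$-subset of $X_r$ is tied to a large core in $G'$. For each of its vertices, choose a member of $\mathcal P_r$ first entering there, and take the preceding vertex. At least $b/2=4(t+s')+3$ of these predecessors are distinct; keep one route for each. The reversed initial subroutes tie the predecessors to $U$ in $K$. So they are $(t+s')$-attached to $\nu$ in $K$.

Finally, $X\cap V(K)$ is $t$-attached to $\nu$ in $K$. Given a split of $K$ of order at most $t$, use its restriction to $C$ to refine our split of $G_1$, and add the rest of its guard. The order is at most $a$. The earlier claim then gives a route in $G_1$ from $X$ to the giant that avoids both guards. This route meets the even part $C$, so it avoids $C'$ and lies in $K$.

Lemma 4.3 now provides $X_0$ and $Y$. ∎

## 8. Proof of Theorem 3

Suppose $\operatorname{pmw}(G)$ is sufficiently large. Proposition 3.3 gives a large core, and one end from each of any number of its edges forms a set tied to it. Apply Lemma 7.1 repeatedly, choosing the parameters backwards.

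For any prescribed $t,m$, we obtain disjoint subgraphs $K_0,\dots,K_{m+1}$, with $t$ edges, called *connectors*, between each two consecutive ones. In each $K_j$, the ends of the connectors are distinct and form a flexible set.

Put $r=|V(W_k)|/2$ and $d=2^{2r}r+2r+1$. Take $t$ large, and then $m$ large.

Flexibility gives $t$ disjoint paths from $K_0$ to $K_{m+1}$, called *lines*, that cross each of $K_1,\dots,K_m$ in a conformal linkage. Let $N$ consist of every second edge of each line, together with perfect matchings of what the lines leave of $K_1,\dots,K_m$.

*Closing up.* To obtain an odd model of a graph of even order, it suffices to find its sets and edges inside $K_1,\dots,K_m$ and to match all other vertices there. The matching may use connectors to $K_0$ and $K_{m+1}$, provided a spare path from $K_0$ to $K_{m+1}$ remains alternating. Indeed, the numbers of connectors used at the two ends have equal parity. Switch along the spare path if both are odd. Flexibility then completes the matching in $K_0$ and $K_{m+1}$, and $M$ covers the rest of $G$.

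For a connector $e$ at $K_j$, where $1\le j\le m$, an *$e$-path* is an $N$-alternating path that begins with $e$ and then stays in $K_j$. Let $I$ be a set of lines not using $e$. We say that $e$ *sees* $L\in I$ if some $e$-path ends on $L$ and otherwise avoids all lines of $I$. The last edge of such a path is not in $N$.

If $I\ne\emptyset$, then $e$ sees some line. Indeed, add or remove $e$ and a connector of a line of $I$ in $N$. By flexibility, $K_j$ can be rematched accordingly, and the symmetric difference contains an alternating path between these connectors.

**Case 1: in at least $4r+2$ of the $K_j$, some connector sees all lines of some $d$-set.**

Choose $2r$ of them, pairwise non-consecutive and different from $K_1$ and $K_m$. In each, keep the segments of those $d$ lines and their connectors, and reverse the membership in $N$ of the connector that sees them.

Let the *hub* consist of the vertices of this $K_j$ that are off the $d$ lines and are not now matched by a connector. Switching along the $e$-paths shows that the hub has a port adjacent to each of the $d$ segments.

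Use flexibility in the other $K_j$ to join the segments into $d$ disjoint paths from $K_1$ to $K_m$, whose ends have connectors to $K_0$ and $K_{m+1}$. This also matches all vertices of $K_1,\dots,K_m$ outside the paths and hubs.

Properly 2-colour each path, and record the colours at which the hubs attach. Some $r$ paths have the same record, and some $r$ hubs attach to them at the same colour. Trim at most one vertex from each end of these paths so that both ends have that colour, and match the trimmed vertices by connectors. The attachment vertices are now ports of the paths.

Match each unused hub into a separate unused path through its port. Match the rest of the unused paths along themselves, using end connectors where necessary. A spare path remains. So $K_{r,r}$ has an odd model in $G$, and hence so does its spanning subgraph $W_k$, a contradiction.

**Case 2: otherwise.**

Fix one of the many $K_j$ without such a connector. For a set $I$ of lines, say that $L\in I$ *sees* $L'\in I$ if one of its two connectors sees $L'$ relative to $I-L$. Each line sees fewer than $2d$ others.

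This relation is symmetric. Take the witnessing path from its last vertex on $L$ and reverse it. Then prefix the segment of $L'$ that runs from a connector to the landing vertex and ends with an edge of $N$.

Colour each inner vertex of a line *left* or *right* according to which end of its $N$-edge it is, with lines running left to right. Fix a multiple $n$ of four with $n\ge6(2p+1)$, and then a large $\ell$.

Order the lines. In every $\ell$-set, bounded degree gives a line such that neither it nor any line it sees is among the first or last $n+1$. Choose a witnessing path from each of its two connectors. Colour the $\ell$-set by the positions of the lines involved and the colours of the two landing vertices.

Take a large homogeneous set, and in it lines $L_1,\dots,L_{n+1}$ with at least $\ell$ other lines before, between and after them. For each consecutive pair and each of the two witnessing paths, we can extend these lines to an $\ell$-set that puts the pair in the required positions. So every consecutive pair has a path of each of two fixed kinds, one from a left connector and one from a right connector, avoiding the other chosen lines. By pigeonhole, many $K_j$ give the same lines and the same kinds.

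Each such path acts as a single edge, a *rung*, between its two lines. To see this, suppose it starts at the left connector of $L$. Let $x,y$ be the first and last right vertices of $L$ in $K_j$. Let $V^*$ consist of $L[x,y]$ and all vertices of $K_j$ that are off the chosen lines and are not matched by connectors.

Then $N$ perfectly matches $V^*-x$. Switching along $L[x,y]$ matches $V^*-y$. Switching along the witnessing path matches $V^*$ minus the last vertex before the landing. So $V^*$ acts as one right vertex of $L$, with ports for both line edges and for the rung. Symmetrically, a path from a right connector gives a rung at a left vertex.

If one kind of rung has ends of different colours, use it for all consecutive pairs among $L_1,\dots,L_n$. Otherwise the kinds are right–right and left–left, and we use them for alternate pairs. Either way, on each line, rungs to the previous line and rungs to the next line attach at opposite colours.

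Using a later $K_j$ for each rung, place rungs for $L_1L_2,L_2L_3,\dots,L_{n-1}L_n$ in order, and repeat $n$ times. With the sets $V^*$ contracted, the lines and rungs contain a bisubdivision of $F_n$.

Remove $2p+1$ entrances and $2p+1$ exits. Match the unused initial and final segments of the lines along themselves, using end connectors where necessary. Use $N$ elsewhere, with $L_{n+1}$ as the spare path. By Lemma 2.1, we obtain an odd model of a bipartite graph of perfect matching width greater than $p$. This contradicts (∗), and completes the proofs of Theorems 3 and 1. ∎
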